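\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Om}{\mathcal{O}}
\newcommand{\At}{\mathcal{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fin}{\hfill$\blacksquare$\bigskip}

\begin{document}

\begin{center}
{\Large \textbf{Sharp attractor dimension for two-dimensional Navier-Stokes flows\\[1mm] with periodic or Navier-slip boundary conditions}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Kraichnan's theory of two-dimensional turbulence predicts that a flow in a domain $\Om$ has about $|\Om|/\ell^{2}$ degrees of freedom, where $\ell$ is the enstrophy dissipation length. For periodic flows, Constantin, Foias and Temam bounded the dimension of the global attractor by this number times a logarithmic factor. We remove the logarithm. It follows that the largest dimension at Grashof number $G$ has exactly the order $G^{2/3}$. We also prove Kraichnan's bound in every smooth, bounded, simply connected domain with the Navier-slip boundary condition (with friction), and show that its order is attained in each such domain. For these walls, the estimate in terms of the Grashof number improves from $G$ to $G^{5/6+\varepsilon}$.
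\end{abstract}

\section{Introduction}

This article concerns the number of degrees of freedom of a two-dimensional viscous incompressible fluid. The velocity $y$ and the pressure $\pi$ obey the Navier-Stokes equations
\begin{equation}
\partial_t y+y\cdot\nabla y+\nabla\pi=\nu\Delta y+U,\qquad \dv y=0\qquad\text{in }\Om\times(0,\infty),\label{NS}
\end{equation}
where $\nu>0$ is the viscosity and $U$ is a time-independent body force. The long time dynamics takes place on a compact global attractor $\At$, whose fractal dimension $\dim_F\At$ is the usual measure of the number of degrees of freedom. Let $\chi$ be the mean rate of enstrophy dissipation per unit area. According to Kraichnan \cite{Kr}, the smallest active scale is $\ell=(\nu^3/\chi)^{1/6}$, so one expects
\begin{equation}
\dim_F\At\le C\,(1+\mathcal{N}),\qquad \mathcal{N}=|\Om|/\ell^{2}.\label{Kr}
\end{equation}

For periodic flows, Constantin, Foias and Temam \cite{CFT} (see also \cite{DG}) proved, for large values of the parameters, that
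\begin{equation}
\dim_F\At\le C\,\mathcal{N}(1+\log\mathcal{N})^{1/3},\qquad
\dim_F\At\le C\,G^{2/3}(1+\log G)^{1/3},\label{CFT}
\end{equation}
where $G=\|U\|_2/\nu^2$ is the Grashof number. Liu \cite{Liu} exhibited forces for which the dimension is at least $cG^{2/3}$. To our knowledge, it has remained undecided whether the logarithm in \eqref{CFT} is necessary.

Less is known when the domain has a boundary $\Gamma$. We consider the Navier boundary condition
\begin{equation}
y\cdot\mathrm{n}=0,\qquad [2(Dy)\mathrm{n}+\gamma y]\cdot\tau=0\qquad\text{on }\Gamma.\label{Nav}
\end{equation}
Here $\mathrm{n}$ is the exterior unit normal, $\tau=(-n_2,n_1)$, $Dy$ is the symmetric gradient and $\gamma$ is the friction coefficient. If $\gamma$ equals twice the curvature $k$ of $\Gamma$, the vorticity vanishes on the wall. This is the free boundary condition, for which the logarithmic estimate was obtained in \cite{Il} and \cite{Zi}. Any other friction coefficient makes the wall produce vorticity, and the cancellation behind \eqref{CFT} is lost. The available estimates then rest on the kinetic energy and the Lieb-Thirring inequality, and they are linear in $G$. We refer to \cite{Te} for the Dirichlet condition and to \cite{PZ} for slip conditions. Lower bounds in bounded domains were recently obtained in \cite{KISZ}.

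We prove \eqref{Kr} both on the torus and under condition \eqref{Nav}, and we show that its order is attained in every domain considered. On the torus, and for the free boundary condition, this gives the exact order $G^{2/3}$. For general friction it gives $\dim_F\At\le C_\varepsilon G^{5/6+\varepsilon}$. We do not know whether the exponent $5/6$ is optimal. Our constants depend on $\gamma$, and the Dirichlet condition is not covered.

Our starting point is the treatment of the Navier condition by Chemetov and Cipriano \cite{CC} in their study of stochastic second grade fluids. They use the identity $\curl y=(2k-\gamma)\,y\cdot\tau$ on $\Gamma$ (cf. \cite{CMR}, \cite{Ke}) and subtract from the vorticity an extension of the right hand side, which produces a homogeneous Dirichlet problem. They also perform their estimates in an inner product built from a curl, in which the transport term drops out. We combine these two devices and measure volumes in the phase space by the $L^2$ norm of the modified vorticity. In this metric, what remains of the linearized convective term involves no derivative of the velocity perturbation, even though it contains the pressure.

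The second ingredient is an estimate for the trace of this remainder. The logarithm in \eqref{CFT} comes from a pointwise bound for the velocities of an arbitrary orthonormal family. We compute the trace in the fixed eigenbasis of the Laplacian, where a pointwise bound is only needed on each dyadic block. Dyadic splittings of this kind are familiar from estimates of singular values \cite{Cw}.

The article is organized as follows. Section 2 fixes the functional setting and recalls the classical criterion for the dimension. Section 3 contains the lemmas on the modified vorticity and the trace inequality. The bound \eqref{Kr} is proved in Section 4. In Section 5 we express it in terms of the force, and Section 6 deals with optimality.

\section{Functional setting and notations}

Let $\Om\subset\mathbb{R}^2$ be a bounded, simply connected domain of class $C^\infty$, and let $\gamma\in C^\infty(\Gamma)$. We write $(\cdot,\cdot)$ for the inner product of $L^2(\Om)$ and $\|\cdot\|_p$ for the norm of $L^p(\Om)$. We set $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl y=\partial_1y_2-\partial_2y_1$ and
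\begin{align*}
H&=\{y\in L^2(\Om)\mid \dv y=0\text{ in }\Om,\ y\cdot\mathrm{n}=0\text{ on }\Gamma\},\\
V&=H\cap H^1(\Om),\qquad W=\{y\in V\cap H^2(\Om)\mid y\text{ satisfies \eqref{Nav}}\}.
\end{align*}
The Helmholtz projector onto $H$ is $\PP$, and $\QQ=I-\PP$. Both are bounded on $L^p(\Om)$ for $1<p<\infty$. We assume that
\begin{equation}
a(y,y)=2\|Dy\|_2^2+\int_\Gamma\gamma|y|^2\ge c\|y\|_{H^1}^2,\qquad\forall y\in V.\label{coer}
\end{equation}
This holds if $\gamma>0$, by Korn's inequality. It also holds if $\gamma=2k$, since then $a(y,y)=\|\curl y\|_2^2$. The letters $c,C$ denote positive constants depending only on $\Om$ and $\gamma$. Any further dependence is shown by a subscript.

The \emph{periodic case} is treated at the same time. There $\Om$ is a flat torus and $\Gamma=\emptyset$. Velocities and vorticities have zero mean, and $H^1_0$ stands for the functions in $H^1$ with zero mean.

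The Stokes operator $A=-\PP\Delta$ associated with the form $a$ is self-adjoint and positive, with domain $W$ (see \cite{CMR}, \cite{Ke} and Lemma 3.2 in \cite{CC}). Since $\Delta y=\nabla^\perp\curl y$, we have
\begin{equation}
\|y\|_{H^2}\le C\|Ay\|_2\le C\|\nabla\curl y\|_2,\qquad\forall y\in W.\label{H2}
\end{equation}
Let $U\in H$. The classical two-dimensional theory \cite{CF}, \cite{Te} uses only \eqref{coer}, \eqref{H2} and the identity $(y\cdot\nabla z,z)=0$, so it applies here. It provides a semigroup $S(t)$ with a global attractor $\At$, which is compact in $V$ and bounded in $H^2(\Om)$. Every point of $\At$ lies on a trajectory $y\in C^1(\mathbb{R};W)$ contained in $\At$.

\begin{definition}
The enstrophy dissipation rate and the Kraichnan number are
\[
\chi=\frac{\nu}{|\Om|}\limsup_{t\to\infty}\sup_{y_0\in\At}\frac1t\int_0^t\|\nabla\curl S(s)y_0\|_2^2\,ds,\qquad
\mathcal{N}=|\Om|\Big(\frac{\chi}{\nu^3}\Big)^{1/3}.
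\]
The size of the force is measured by $G=\nu^{-2}\|U\|_2$ and $G_*=1+\nu^{-2}\|U\|_{V'}$, where $V$ carries the $H^1$ norm.
\end{definition}

The substitution $y(t)=\nu\tilde y(\nu t)$, $U=\nu^2\tilde U$ changes neither these three numbers $\mathcal{N},G,G_*$ nor the dimension of $\At$. Hence \emph{we take $\nu=1$ in all proofs}, and we put $\eta=|\Om|\chi$, so that $\mathcal{N}=|\Om|^{2/3}\eta^{1/3}$. The Hausdorff and fractal dimensions $\dim_H\le\dim_F$ are taken in $V$. Upper bounds in $V$ imply the same bounds in $H$.

We shall use the following criterion of Constantin, Foias and Temam (see Sections V.2 and V.3 of \cite{Te}). Let $\At$ be a compact subset of a Hilbert space with $S(t)\At=\At$. Suppose that $S(t)$ is uniformly differentiable on $\At$, that its differential is the solution operator of the linearized equation $\partial_t\phi=L_{y(t)}\phi$, where $y(t)=S(t)y_0$, and that this operator is bounded uniformly for $y_0\in\At$ and $t\in[0,1]$. Define
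\[
q_N=\limsup_{t\to\infty}\ \sup\ \frac1t\int_0^t\sum_{j=1}^N\langle L_{y(s)}\phi_j(s),\phi_j(s)\rangle\,ds.
\]
Here $\{\phi_j(s)\}$ is an orthonormal basis of the span of $N$ independent solutions of the linearized equation, and the supremum runs over these solutions and over $y_0\in\At$. Then
\begin{equation}
q_N<0\quad\Longrightarrow\quad\dim_F\At\le N\max_{1\le j\le N}\Big(1+\frac{(q_j)_+}{|q_N|}\Big).\label{crit}
\end{equation}

\section{Preliminary results}

For $y\in V\cap H^2(\Om)$, the second condition in \eqref{Nav} is equivalent to
\begin{equation}
\curl y=(2k-\gamma)\,y\cdot\tau\qquad\text{on }\Gamma\label{curlb}
\end{equation}
(see Lemma 3.1 in \cite{CC} and its proof). Let $b$ be a smooth vector field on $\overline\Om$ with $b=(2k-\gamma)\tau$ on $\Gamma$. We take $b=0$ in the periodic case and when $\gamma=2k$. The \emph{modified vorticity} is
\[
Zy=\curl y-b\cdot y .
\]
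For $F\in L^2(\Om)$ and $\theta\in H^1_0(\Om)$, an integration by parts gives
\begin{equation}
\langle Z\PP F,\theta\rangle=-(F,\nabla^\perp\theta)-(b\cdot\PP F,\theta).\label{ZF}
\end{equation}
The first lemma shows that $Zy$ determines $y$, with no smallness condition on $b$.

\begin{lemma}\label{iso}
The operator $Z$ is an isomorphism from $H$ onto $H^{-1}(\Om)$, from $V$ onto $L^2(\Om)$, and from $W$ onto $H^1_0(\Om)$.
\end{lemma}

\textbf{Proof.} The periodic case follows from Fourier series. In a simply connected domain, the map $\psi\mapsto\nabla^\perp\psi$ is an isomorphism from $H^{m+2}\cap H^1_0$ onto $H\cap H^{m+1}$ for $m=-1,0,1$, and
\[
Z\nabla^\perp\psi=\Delta\psi-b\cdot\nabla^\perp\psi .
\]
This elliptic operator has no term of order zero, so it obeys the maximum principle. It is therefore an isomorphism from $H^{m+2}\cap H^1_0$ onto $H^m$ (Theorems 8.3 and 8.13 in \cite{GT}). Finally, \eqref{curlb} says that $y\in V\cap H^2$ belongs to $W$ exactly when $Zy=0$ on $\Gamma$. \fin

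We write $K=Z^{-1}$ and endow $V$ with the inner product
\begin{equation}
\langle y,\phi\rangle_*=(Zy,Z\phi).\label{star}
\end{equation}
Its norm $\|\cdot\|_*$ is equivalent to the $H^1$ norm. For $y\in H$ and $\phi\in W$, the right hand side of \eqref{star} is understood as the duality between $H^{-1}$ and $H^1_0$.

Unlike the curl, the operator $Z$ does not annihilate gradients, so the pressure enters the equation for $Zy$. The next lemma shows that this costs no derivative of the perturbation.

\begin{lemma}\label{nonlin}
For $y,\phi\in W$ we have
\begin{equation}
Z\PP(y\cdot\nabla\phi+\phi\cdot\nabla y)=y\cdot\nabla Z\phi+R_y\phi,\label{id}
\end{equation}
where
\[
R_y\phi=\phi\cdot\nabla Zy+2\,(Db)y\cdot\phi+2\,b\cdot\QQ(\phi\cdot\nabla y).
\]
In particular,
\begin{equation}
\|R_y\phi\|_2\le\|\sigma_y\phi\|_2\qquad\text{with}\quad\sigma_y=C\,(|y|+|\nabla y|+|\nabla^2y|).\label{R}
\end{equation}
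\end{lemma}

\textbf{Proof.} Put $F=y\cdot\nabla\phi+\phi\cdot\nabla y$. Since both fields are divergence free,
\[
y\cdot\nabla\phi-\phi\cdot\nabla y=\nabla^\perp(y_1\phi_2-y_2\phi_1).
\]
Both fields are tangent to $\Gamma$, so $y_1\phi_2-y_2\phi_1$ vanishes there. Hence the last expression belongs to $H$, and
\[
\QQ F=2\,\QQ(\phi\cdot\nabla y).
\]
Polarizing the identity $\curl(y\cdot\nabla y)=y\cdot\nabla\curl y$, we get
\begin{align*}
\curl F&=y\cdot\nabla(Z\phi+b\cdot\phi)+\phi\cdot\nabla(Zy+b\cdot y)\\
&=y\cdot\nabla Z\phi+\phi\cdot\nabla Zy+b\cdot F+2\,(Db)y\cdot\phi .
\end{align*}
As $Z\PP F=\curl F-b\cdot F+b\cdot\QQ F$, we obtain \eqref{id}. Estimate \eqref{R} follows because $\QQ$ is a contraction in $L^2(\Om)$. \fin

We now prove the inequality which removes the logarithm. Let $\{e_i\}$ be an orthonormal basis of $L^2(\Om)$ formed by eigenfunctions of $-\Delta$ in $H^1_0(\Om)$, with eigenvalues $\lambda_1\le\lambda_2\le\dots$. We recall that
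\begin{equation}
\lambda_i\ge c\,i,\qquad i\in\mathbb{N}.\label{weyl}
\end{equation}

\begin{lemma}\label{trace}
Let $\sigma\in L^2(\Om)$, and let $R:W\to L^2(\Om)$ be a linear operator such that $\|R\phi\|_2\le\|\sigma\phi\|_2$ for all $\phi\in W$. If $\theta_1,\dots,\theta_N\in H^1_0(\Om)$ are orthonormal in $L^2(\Om)$, then
\begin{equation}
\Big|\sum_{j=1}^N(RK\theta_j,\theta_j)\Big|\le C\,\|\sigma\|_2\,\mathcal{E}^{1/4},\qquad\mathcal{E}=\sum_{j=1}^N\|\nabla\theta_j\|_2^2.\label{tr}
\end{equation}
\end{lemma}

\textbf{Proof.} \textit{Step 1. Change of basis.} Let $\Pi$ be the orthogonal projection of $L^2(\Om)$ onto the span of the $\theta_j$. The operator $RK$ is bounded from $H^1_0$ to $L^2$, since $W\subset L^\infty$. The expansion $\theta_j=\sum_i(\theta_j,e_i)e_i$ converges in $H^1_0$. Therefore
\begin{equation}
\sum_{j=1}^N(RK\theta_j,\theta_j)=\sum_{i=1}^\infty(RKe_i,\Pi e_i),\qquad\sum_{i=1}^\infty\lambda_i\|\Pi e_i\|_2^2=\mathcal{E}.\label{basis}
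\end{equation}
For $\Lambda\in2^{\mathbb{Z}}$, let $I_\Lambda=\{i\mid\Lambda\le\lambda_i<2\Lambda\}$. By \eqref{weyl}, this set has at most $C\Lambda$ elements. Since $\|\Pi e_i\|_2\le1$, it follows that
\begin{equation}
\sum_{i\in I_\Lambda}\|\Pi e_i\|_2^2\le C\min\{\Lambda,\ \mathcal{E}/\Lambda\}.\label{occ}
\end{equation}

\textit{Step 2. A pointwise bound on one block.} Let $\theta$ be a linear combination of the $e_i$, $i\in I_\Lambda$, with $\|\theta\|_2=1$. Agmon's inequality and Lemma \ref{iso} give
\[
\|K\theta\|_\infty^2\le C\|K\theta\|_2\|K\theta\|_{H^2}\le C\|\theta\|_{H^{-1}}\|\nabla\theta\|_2\le C\Lambda^{-1/2}(2\Lambda)^{1/2}\le C .
\]
We fix a point $x$ and one component of $K\theta(x)$, and maximize over such $\theta$. This yields $\sum_{i\in I_\Lambda}|Ke_i(x)|^2\le C$, uniformly in $x$ and $\Lambda$. Hence
\begin{equation}
\sum_{i\in I_\Lambda}\|RKe_i\|_2^2\le\int_\Om\sigma^2\sum_{i\in I_\Lambda}|Ke_i|^2\le C\|\sigma\|_2^2.\label{HS}
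\end{equation}

\textit{Step 3. Summation.} We apply the Cauchy-Schwarz inequality on each block in \eqref{basis}. By \eqref{occ} and \eqref{HS}, the left hand side of \eqref{tr} is at most
\[
C\|\sigma\|_2\Big(\sum_{\Lambda\le\mathcal{E}^{1/2}}\Lambda^{1/2}+\sum_{\Lambda>\mathcal{E}^{1/2}}\mathcal{E}^{1/2}\Lambda^{-1/2}\Big).
\]
Both sums are geometric, and each is bounded by $C\mathcal{E}^{1/4}$. \fin

\section{Upper bound for the dimension}

The purpose of this section is to prove our main result.

\begin{theorem}\label{main}
Let $\Om$ be a flat torus, or a smooth, bounded, simply connected domain with the boundary condition \eqref{Nav} satisfying \eqref{coer}. Then, for every $\nu>0$ and $U\in H$,
\[
\dim_F\At\le C\,(1+\mathcal{N}),
\]
where $C$ depends only on $\Om$ and $\gamma$.
\end{theorem}

The proof consists in applying \eqref{crit} in the space $V$ with the inner product \eqref{star}. The linearization of \eqref{NS} at $y\in W$ is
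\[
L_y\phi=\PP(\Delta\phi-y\cdot\nabla\phi-\phi\cdot\nabla y),\qquad\phi\in W .
\]

\begin{lemma}\label{traceL}
Let $y\in W$, and let $\phi_1,\dots,\phi_N\in W$ be orthonormal with respect to \eqref{star}. Then
\begin{equation}
\sum_{j=1}^N\langle L_y\phi_j,\phi_j\rangle_*\le-\frac14\sum_{j=1}^N\|\nabla Z\phi_j\|_2^2+CN+C\|y\|_{H^2}^{4/3}.\label{trL}
\end{equation}
\end{lemma}

\textbf{Proof.} Put $\theta_j=Z\phi_j\in H^1_0(\Om)$. By Lemma \ref{iso}, $\|\phi_j\|_{H^1}\le C$ and $\|\phi_j\|_{H^2}\le C\|\nabla\theta_j\|_2$. Using \eqref{ZF} and $\Delta\phi_j=\nabla^\perp(\theta_j+b\cdot\phi_j)$, we find
\begin{align*}
\langle Z\PP\Delta\phi_j,\theta_j\rangle&=-\|\nabla\theta_j\|_2^2-(\nabla(b\cdot\phi_j),\nabla\theta_j)-(b\cdot\PP\Delta\phi_j,\theta_j)\\
&\le-\|\nabla\theta_j\|_2^2+C\|\nabla\theta_j\|_2\le-\tfrac12\|\nabla\theta_j\|_2^2+C .
\end{align*}
For the convective term we use Lemma \ref{nonlin}. We have $(y\cdot\nabla\theta_j,\theta_j)=0$, and Lemma \ref{trace} applies to $R_y$ by \eqref{R}. Thus
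\[
\sum_{j=1}^N\langle L_y\phi_j,\phi_j\rangle_*\le-\tfrac12\mathcal{E}+CN+C\|y\|_{H^2}\mathcal{E}^{1/4},
\]
and Young's inequality gives \eqref{trL}. \fin

The case $N=1$ of this lemma reads, by homogeneity,
\begin{equation}
\langle L_y\phi,\phi\rangle_*\le-\tfrac14\|\nabla Z\phi\|_2^2+C\big(1+\|y\|_{H^2}^{4/3}\big)\|\phi\|_*^2,\qquad\forall\phi\in W.\label{gard}
\end{equation}
It provides the stability and differentiability properties required by the criterion.

\begin{lemma}\label{diff}
Let $y,\tilde y$ be trajectories in $\At$, and let $T>0$. For each $\phi_0\in V$, the problem $\partial_t\phi=L_{y(t)}\phi$, $\phi(0)=\phi_0$, has a unique solution in $C([0,T];V)\cap L^2(0,T;W)$, and $\|\phi(t)\|_*\le M\|\phi_0\|_*$. If $\phi_0=\tilde y(0)-y(0)$, then
\[
\|\tilde y(t)-y(t)-\phi(t)\|_*\le M\|\phi_0\|_*^2,\qquad t\in[0,T].
\]
The constant $M$ depends on $T$ and on the data, but not on the trajectories.
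\end{lemma}

\textbf{Proof.} The attractor is bounded in $H^2(\Om)$. Hence the operators $ZL_{y(t)}K$ are uniformly bounded from $H^1_0$ to $H^{-1}$, and by \eqref{gard} they satisfy a uniform G\aa rding inequality. The first assertion follows from Lions' theorem on linear parabolic problems.

The difference $w=\tilde y-y$ solves $\partial_tw=L_{(y+\tilde y)/2}\,w$. So \eqref{gard} and Gronwall's inequality give
\begin{equation}
\sup_{t\in[0,T]}\|w\|_*^2+\int_0^T\|w\|_{H^2}^2\,dt\le M\|\phi_0\|_*^2.\label{stab}
\end{equation}
The remainder $r=w-\phi$ solves $\partial_tr=L_yr-\PP(w\cdot\nabla w)$ with $r(0)=0$. By \eqref{ZF},
\[
|\langle\PP(w\cdot\nabla w),r\rangle_*|\le C\|w\|_{H^2}\|w\|_*\|\nabla Zr\|_2 .
\]
Together with \eqref{gard}, this yields $\frac{d}{dt}\|r\|_*^2\le M\|r\|_*^2+C\|w\|_{H^2}^2\|w\|_*^2$. We conclude by \eqref{stab} and Gronwall's inequality. \fin

\textbf{Proof of Theorem \ref{main}.} By Lemma \ref{diff}, the criterion \eqref{crit} is applicable. For an orthonormal family as in Lemma \ref{traceL}, the variational principle and \eqref{weyl} give
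\[
\sum_{j=1}^N\|\nabla Z\phi_j\|_2^2\ge\lambda_1+\dots+\lambda_N\ge cN^2 .
\]
We average \eqref{trL} in time, and use \eqref{H2} and H\"older's inequality. The result is
\[
q_N\le-\kappa_1N^2+\kappa_2\quad\text{for all }N,\qquad\text{with}\quad\kappa_1=c,\quad\kappa_2=C(1+\eta^{2/3}).
\]
Let $N$ be the least integer such that $\kappa_1N^2\ge2\kappa_2$. Then $q_N\le-\kappa_2$, while $q_j\le\kappa_2$ for every $j$. Therefore $\dim_F\At\le2N\le C(1+\eta^{1/3})\le C(1+\mathcal{N})$. \fin

\section{Estimates in terms of the Grashof number}

In this section we bound the enstrophy dissipation by the size of the force.

\begin{theorem}\label{grashof}
Under the assumptions of Theorem \ref{main}, let $G\ge1$.

\textrm{(i)} In the periodic case, and in the case $\gamma=2k$, we have $\mathcal{N}\le CG^{2/3}$ and
\[
\dim_F\At\le C\,G^{2/3}.
\]

\textrm{(ii)} In the general case we have, for every $\varepsilon>0$,
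\begin{equation}
\mathcal{N}+\dim_F\At\le C_\varepsilon\big(G^{2/3}+G_*^{7/12}G^{1/4+\varepsilon}\big).\label{Ggen}
\end{equation}
In particular, $\dim_F\At\le C_\varepsilon G^{5/6+\varepsilon}$.
\end{theorem}

Let us notice that $1\le G_*\le2G$. The energy equality and \eqref{coer} give $\frac{d}{dt}\|y\|_2^2+c\|y\|_{H^1}^2\le CG_*^2$. Hence the trajectories in $\At$ satisfy
\begin{equation}
\|y(t)\|_2\le CG_*,\qquad\int_0^t\|y\|_{H^1}^2\,ds\le C(1+t)\,G_*^2.\label{energy}
\end{equation}
For part (ii) we need bounds on the vorticity which are linear in $G$. As in \cite{LNP}, we compare the vorticity with its largest boundary value. Since the force is only square integrable, we do so by Stampacchia's truncation method.

\begin{lemma}\label{Lp}
For every $p\in[2,\infty)$ and $y\in\At$, we have $\|y\|_{W^{1,p}}\le C_pG$.
\end{lemma}

\textbf{Proof.} Define
\[
s_0=\|2k-\gamma\|_{L^\infty(\Gamma)}\sup_{y\in\At}\|y\|_\infty<\infty,\qquad
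\mathfrak{m}(s)=\sup_{y\in\At}\big|\{|\curl y|>s\}\big| .
\]
Along a trajectory in $\At$, the vorticity $\omega=\curl y$ solves
\begin{equation}
\partial_t\omega+y\cdot\nabla\omega-\Delta\omega=\curl U\qquad\text{in }H^{-1}(\Om).\label{vort}
\end{equation}
If $s\ge s_0$, the function $\zeta=(|\omega|-s)_+\operatorname{sign}\omega$ belongs to $H^1_0(\Om)$, by \eqref{curlb}. Testing \eqref{vort} with $\zeta$, we obtain
\[
\frac{d}{dt}\|\zeta\|_2^2+\|\nabla\zeta\|_2^2\le G^2 .
\]
Sobolev's inequality gives $\|\zeta\|_2^2\le C_0\|\nabla\zeta\|_1^2\le C_0\,\mathfrak{m}(s)\|\nabla\zeta\|_2^2$. The trajectory is bounded on the whole time axis, so Gronwall's inequality, started at $-\infty$, yields $\|\zeta(t)\|_2^2\le C_0\,\mathfrak{m}(s)G^2$. By Chebyshev's inequality,
\[
\mathfrak{m}\big(s+\sqrt{2C_0}\,G\big)\le\tfrac12\,\mathfrak{m}(s),\qquad s\ge s_0 .
\]
Thus $\mathfrak{m}(s_0+j\sqrt{2C_0}\,G)\le2^{-j}|\Om|$ for all $j\in\mathbb{N}$. With the elliptic estimate for the stream function, this gives
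\begin{equation}
\|y\|_{W^{1,p}}\le C_p\|\omega\|_p\le C_p(s_0+G),\qquad\forall y\in\At.\label{Lp1}
\end{equation}
We recall the Gagliardo-Nirenberg inequality
\begin{equation}
\|y\|_\infty^2\le C_p\,\|y\|_2^{1-\frac1{p-1}}\,\|y\|_{W^{1,p}}^{1+\frac1{p-1}},\qquad p>2.\label{GN}
\end{equation}
Taking $p=4$ and using \eqref{energy} and \eqref{Lp1}, we get $s_0\le CG^{1/3}(s_0+G)^{2/3}$. Hence $s_0\le CG$, and the lemma follows from \eqref{Lp1}. \fin

\textbf{Proof of Theorem \ref{grashof}.} By Theorem \ref{main}, it is enough to estimate $\eta$. In case (i) we have $\omega\in H^1_0(\Om)$. Testing \eqref{vort} with $\omega$ gives $\frac{d}{dt}\|\omega\|_2^2+\|\nabla\omega\|_2^2\le G^2$, so $\eta\le G^2$.

In case (ii) we concentrate the field $b$ in a thin boundary layer, in the manner of Hopf's classical extension of boundary data. The argument has three steps.

\textit{Step 1. The boundary layer.} Let $\rho$ be the distance to $\Gamma$, and let $\Om_\delta=\{x\in\Om\mid\rho(x)<\delta\}$. We fix $\delta_0\in(0,1]$ so small that normal coordinates are smooth on $\overline{\Om_{\delta_0}}$. Integration along the normals gives, for $\delta\le\delta_0$,
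\begin{equation}
\|f\|_{L^2(\Om_\delta)}\le C\delta^{1/2}\|f\|_{H^1},\qquad
\|g\|_{L^p(\Om_\delta)}\le C\delta\|\nabla g\|_{L^p(\Om_\delta)}\quad\text{if }g=0\text{ on }\Gamma.\label{layer}
\end{equation}
Let $\vartheta$ be a smooth function equal to $1$ near $0$ and vanishing on $[1,\infty)$. We set
\[
b_\delta=\vartheta(\rho/\delta)\,b,\qquad z=\omega-b_\delta\cdot y\in H^1_0(\Om).
\]
By \eqref{layer}, with constants independent of $\delta$,
\begin{equation}
\|z\|_2\le C\|y\|_{H^1},\qquad\|\nabla z-\nabla\omega\|_2\le C\delta^{-1/2}\|y\|_{H^1}.\label{zw}
\end{equation}

\textit{Step 2. The enstrophy inequality.} The identities \eqref{ZF} and \eqref{id} hold with $b_\delta$ in place of $b$. Using the second one with $\phi=y$, we obtain
\[
\frac12\frac{d}{dt}\|z\|_2^2=-(\nabla\omega,\nabla z)-(b_\delta\cdot\PP\Delta y,z)-(U,\nabla^\perp z)-(b_\delta\cdot U,z)-(h,z),
\]
where
\[
h=\vartheta(\rho/\delta)\,(Db)y\cdot y+\delta^{-1}\vartheta'(\rho/\delta)\,(y\cdot\nabla\rho)(b\cdot y)+b_\delta\cdot\QQ(y\cdot\nabla y).
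\]
The function $h$ vanishes outside $\Om_\delta$, so $|(h,z)|\le C\delta\|h\|_2\|\nabla z\|_2$ by \eqref{layer}. Since $\|\Delta y\|_2=\|\nabla\omega\|_2$, estimates \eqref{zw} and Young's inequality lead to
\begin{equation}
\frac{d}{dt}\|z\|_2^2+\|\nabla\omega\|_2^2\le C\big(G^2+\delta^{-1}\|y\|_{H^1}^2+\delta^2\|h\|_2^2\big).\label{ens}
\end{equation}
Let $p>2$. As $y\cdot\nabla\rho=0$ on $\Gamma$, the second inequality in \eqref{layer} and the boundedness of $\QQ$ give $\|h\|_p\le C_p\|y\|_\infty\|y\|_{W^{1,p}}$. By H\"older's inequality, Lemma \ref{Lp}, \eqref{energy} and \eqref{GN},
\[
\|h\|_2^2\le C\delta^{1-\frac2p}\|h\|_p^2\le C_p\,\delta^{1-\frac2p}\,G_*\,G^{3+\frac1{p-1}} .
\]

\textit{Step 3. The choice of $\delta$.} We average \eqref{ens} in time. The norm $\|z\|_2$ is bounded on $\At$, so \eqref{energy} yields
\[
\eta\le C_p\Big(G^2+\delta^{-1}G_*^2+\delta^{3-\frac2p}\,G_*\,G^{3+\frac1{p-1}}\Big).
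\]
We choose $\delta=\delta_0\big(G_*/(2G^3)\big)^{1/4}$, which satisfies $cG^{-3/4}\le\delta\le\delta_0$. Then
\[
\eta\le C_p\Big(G^2+G_*^{7/4}\,G^{\frac34+\frac3{2p}+\frac1{p-1}}\Big).
\]
Taking $p$ large and extracting the cube root, we arrive at \eqref{Ggen}. The last assertion follows from $G_*\le2G$. \fin

\section{Optimality of the estimates}

We finally show that the orders in Theorem \ref{main} and in Theorem \ref{grashof}(i) cannot be lowered in any domain.

\begin{theorem}\label{sharp}
Let $\Om$ and $\gamma$ be as in Theorem \ref{main}, and let $\nu>0$. For every sufficiently large $n\in\mathbb{N}$ there is a smooth force $U_n\in H$ such that each of the numbers
\[
\dim_H\At,\qquad\dim_F\At,\qquad\mathcal{N},\qquad G^{2/3}
\]
lies between $cn^2$ and $Cn^2$.
\end{theorem}

On the torus the lower bound is due to Liu \cite{Liu}. In a domain we follow the idea of Kostianko, Ilyin, Stone and Zelik \cite{KISZ}, which is to place many well separated copies of an unstable vortex. We include a proof, since we need the result for the Navier condition.

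We use the following theorem of Vishik \cite{Vi}, in the compactly supported form given in Section 2 of \cite{ABC}. For $m\ge2$, let $L^2_m$ consist of the functions in $L^2(\mathbb{R}^2)$ which are invariant under the rotation by $2\pi/m$. For $\theta\in L^2_m$, let $K_0\theta$ be the divergence free field with the same symmetry, with curl $\theta$ and with gradient in $L^2$. \emph{There exist $m\ge2$ and a field $v_0=\Omega(|x|)x^\perp\in C_c^\infty(\mathbb{R}^2)$ such that the operator}
\begin{equation}
\theta\mapsto-v_0\cdot\nabla\theta-J\theta,\qquad J\theta=K_0\theta\cdot\nabla\curl v_0,\label{vishik}
\end{equation}
\emph{has an eigenvalue with positive real part in $L^2_m$.}

In the spectral arguments below all spaces are complexified. Let $\PP_0$ be the Helmholtz projector of $\mathbb{R}^2$. For $\operatorname{Re}\mu>0$ and a matrix field $F\in L^2(\mathbb{R}^2)$ we set
\[
\mathcal{R}_0(\mu)F=-(\mu-\Delta)^{-1}\PP_0\dv F\in H^1(\mathbb{R}^2).
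\]
We denote by $B(x,r)$ the disc with centre $x$ and radius $r$, and by $X_0$ the space of matrix fields in $L^2(B(0,1))$, extended by zero.

\begin{lemma}\label{vortex}
There exist a field $v\in C_c^\infty(B(0,1))$ of the form $\tilde\Omega(|x|)x^\perp$ and a number $\mu_0$ with $\operatorname{Re}\mu_0>0$ such that $I-M_0(\mu_0)$ is not invertible on $X_0$, where
\[
M_0(\mu)F=v\otimes\mathcal{R}_0(\mu)F+\mathcal{R}_0(\mu)F\otimes v .
\]
\end{lemma}

\textbf{Proof.} By symmetry, $K_0\theta$ has zero mean on discs centred at the origin. Hence $J$ is compact on $L^2_m$, by the theorems of Poincar\'e and Rellich. The operators $T_\epsilon=\epsilon\Delta-v_0\cdot\nabla$, $\epsilon\ge0$, generate contraction semigroups on $L^2_m$. As $\epsilon\to0$ they converge on $C_c^\infty\cap L^2_m$, which is a core for $T_0$. So their resolvents converge strongly, and
\[
I+(\mu-T_\epsilon)^{-1}J\longrightarrow I+(\mu-T_0)^{-1}J
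\]
in norm, locally uniformly in $\{\operatorname{Re}\mu>0\}$. The limit is not invertible at the unstable eigenvalue of \eqref{vishik}. This point is isolated among such points, by the analytic Fredholm theorem. For small $\epsilon>0$, the left hand side must fail to be invertible at some nearby $\mu$. Otherwise the maximum principle on a small disc would bound the inverses uniformly at the eigenvalue, and the limit would be invertible there.

We fix such $\epsilon$ and $\mu$, and put $v=v_0/\epsilon$, $\mu_0=\mu/\epsilon$. There is $\theta\ne0$ in $L^2_m$ such that, with $\phi=K_0\theta$ and $F=v\otimes\phi+\phi\otimes v$,
\[
(\mu_0-\Delta)\theta=-v\cdot\nabla\theta-\phi\cdot\nabla\curl v=-\curl\dv F .
\]
In particular $F\neq0$. The field $\phi-\mathcal{R}_0(\mu_0)F$ has zero curl and divergence, and its gradient is in $L^2$. So it is constant, and it vanishes by symmetry. Thus $F=M_0(\mu_0)F$. The scaling $v\mapsto sv(s\,\cdot)$, $\mu_0\mapsto s^2\mu_0$ brings the support of $v$ into $B(0,1)$. \fin

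\textbf{Proof of Theorem \ref{sharp}.} The operators $M_0(\mu)$ are compact and analytic in $\mu$, and they tend to zero as $\mu\to+\infty$. By the analytic Fredholm theorem, $(I-M_0(\mu))^{-1}$ has a pole at $\mu_0$, of some order $r\ge1$. We choose a circle $\mathcal{C}\subset\{\operatorname{Re}\mu>0\}$ centred at $\mu_0$, with no other pole on it or inside it. Then
\[
E_0=\frac1{2\pi i}\oint_{\mathcal{C}}(\mu-\mu_0)^{r-1}(I-M_0(\mu))^{-1}\,d\mu\ne0 .
\]
The rest of the proof is divided into four steps.

\textit{Step 1. The array of vortices.} Let $d\ge4$ be a number to be fixed independently of $n$. We set
\[
x_j=d\,j\quad\text{for }j\in\{1,\dots,n\}^2,\qquad v_n=\sum_jv(\cdot-x_j).
\]
The discs $B(x_j,1)$ are disjoint and lie in $B(0,2nd)$. We may assume that $0\in\Om$, and we take $s=c_0nd$, with $c_0$ depending only on $\Om$, so that the dilated domain $s\Om$ contains the disc $B(0,5nd)$. In Steps 1--3 we work in $s\Om$, with the friction coefficient $s^{-1}\gamma(\cdot/s)$. Its Stokes operator $A_s$ is self-adjoint and positive.

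Let $X$ be the space of square integrable matrix fields supported in the union of the discs $B(x_j,1)$. It is the orthogonal sum of $n^2$ copies of $X_0$. For $F\in X$ we define, in the weak sense,
\[
\mathcal{R}(\mu)F=-(\mu+A_s)^{-1}\PP\dv F,\qquad\mathcal{B}\phi=v_n\otimes\phi+\phi\otimes v_n,\qquad M(\mu)=\mathcal{B}\mathcal{R}(\mu).
\]

\textit{Step 2. Decoupling of the vortices.} We claim that
\begin{equation}
\Big\|M(\mu)-\bigoplus_jM_0(\mu)\Big\|_{X\to X}\le Cd^{-2},\qquad\mu\in\mathcal{C},\label{dec}
\end{equation}
with $C$ independent of $n$ and $d$. The field $w_0=\mathcal{R}_0(\mu)F$ solves $(\mu-\Delta)w_0+\nabla\pi_0=-\dv F$ in $\mathbb{R}^2$, where
\[
w_0=\nabla^\perp\psi,\qquad\psi=-\mu^{-1}\big(\Delta^{-1}+(\mu-\Delta)^{-1}\big)\curl\dv F,\qquad\pi_0=-\Delta^{-1}\dv\dv F .
\]
Thus $\psi$ and $\pi_0$ are convolutions of $F$ with second derivatives of the Newton and Bessel kernels. For $|x|\ge1$ and $\mu\in\mathcal{C}$, the derivatives of order $l\ge0$ of these convolution kernels are bounded by $C_l|x|^{-2-l}$.

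The diagonal blocks of $\mathcal{B}\mathcal{R}_0(\mu)$ are copies of $M_0(\mu)$. The block with indices $i\ne j$ has norm at most $Cd^{-3}|i-j|^{-3}$. This is summable over $\mathbb{Z}^2$, so by Schur's test the off-diagonal part has norm at most $Cd^{-3}$.

It remains to compare $\mathcal{R}_0$ with $\mathcal{R}$. Let $\xi$ be a cut-off function equal to $1$ on $B(0,3nd)$ and supported in $B(0,4nd)$, with $|\nabla^l\xi|\le C_l(nd)^{-l}$. We put
\[
w=\nabla^\perp(\xi\psi),\qquad f=(\mu-\Delta)w+\nabla(\xi\pi_0)+\dv F .
\]
The field $f$ is supported in the annulus $3nd\le|x|\le4nd$, where the kernel bounds give $|f|\le C(nd)^{-3}\|F\|_1$. Since $\|F\|_1\le Cn\|F\|_2$, we get $\|f\|_2\le Cd^{-2}\|F\|_2$. The field $w$ is divergence free and compactly supported in $s\Om$, so
\[
(\mu+A_s)\big(w-\mathcal{R}(\mu)F\big)=\PP f,\qquad\|w-\mathcal{R}(\mu)F\|_2\le\frac{\|f\|_2}{\operatorname{Re}\mu}\le Cd^{-2}\|F\|_2 .
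\]
As $\mathcal{B}w=\mathcal{B}w_0$, the claim \eqref{dec} follows.

\textit{Step 3. Counting the unstable eigenvalues.} By \eqref{dec}, we can fix $d$ so large that, for every $n$, the operator $I-M(\mu)$ is invertible on $\mathcal{C}$ and
\[
E=\frac1{2\pi i}\oint_{\mathcal{C}}(\mu-\mu_0)^{r-1}(I-M(\mu))^{-1}\,d\mu\qquad\text{satisfies}\qquad\Big\|E-\bigoplus_jE_0\Big\|\le\frac14\|E_0\| .
\]
Let $F_0\in X_0$ be a unit vector with $\|E_0F_0\|_2\ge\frac12\|E_0\|$. Then $E$ is injective on the span of the $n^2$ translates of $F_0$, so the rank of $E$ is at least $n^2$.

The linearized operator at $v_n$ is $L=-A_s-\PP\dv\mathcal{B}$, and it has compact resolvent. It has no eigenvalue on $\mathcal{C}$. Indeed, $L\phi=\mu\phi$ means $\phi=\mathcal{R}(\mu)\mathcal{B}\phi$, which gives $(I-M(\mu))\mathcal{B}\phi=0$ and hence $\phi=0$. Let $\Pi_{\mathcal{C}}$ be the Riesz projection of $L$ associated with $\mathcal{C}$.

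For $F\in X\cap C_c^\infty$ and $\mu\in\mathcal{C}$, the field $\phi=-(\mu-L)^{-1}\PP\dv F$ satisfies $\phi=\mathcal{R}(\mu)(F+\mathcal{B}\phi)$. Therefore
\[
(I-M(\mu))^{-1}F=F-\mathcal{B}(\mu-L)^{-1}\PP\dv F,\qquad EF=-\mathcal{B}\,(L-\mu_0)^{r-1}\Pi_{\mathcal{C}}\,\PP\dv F .
\]
By density, the range of $E$ lies in the finite-dimensional space $\mathcal{B}(\operatorname{Ran}\Pi_{\mathcal{C}})$. Consequently $L$ has at least $n^2$ eigenvalues with positive real part, counted with algebraic multiplicity.

\textit{Step 4. Conclusion.} We return to $\Om$ and set $y_n(x)=s\,v_n(sx)$. This field is a sum of circular vortices with disjoint compact supports. So it belongs to $W$, and $y_n\cdot\nabla y_n$ is a gradient. Hence $y_n$ is a stationary solution for the smooth force $U_n=-\Delta y_n\in H$. Since $s=c_0nd$, we have
\[
G=s^2n\|\Delta v\|_2=c\,n^3,\qquad G_*\le1+\|\nabla y_n\|_2=1+sn\|\nabla v\|_2\le Cn^2 .
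\]
The eigenvalues of $L_{y_n}$ are those of $L$ multiplied by $s^2$. The local unstable manifold of $y_n$, which is tangent to the spectral subspace of the eigenvalues with positive real part, is contained in the attractor (see \cite{BV}). Therefore $\dim_H\At\ge n^2$.

On the other hand, \eqref{Ggen} with $\varepsilon=1/36$ gives
\[
\mathcal{N}\le C\big(n^2+n^{\frac76+\frac34+\frac1{12}}\big)\le Cn^2 .
\]
Combining these facts with Theorem \ref{main}, we obtain
\[
n^2\le\dim_H\At\le\dim_F\At\le C(1+\mathcal{N})\le Cn^2,
\]
which proves the theorem for large $n$. \fin

\end{document}
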